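\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\dual}{\widehat{G}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Progressions in sets of small doubling]{Improved bounds for arithmetic progressions in sets of small doubling}
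\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of an arbitrary abelian group with $|A+A| \leq K|A|$, where $2 \leq K \leq \exp[c_\eps (\log |A|)^{1/4-\eps}]$. We prove that $A$ contains a nontrivial three-term arithmetic progression, and that $A+A$ contains an arithmetic progression or a coset of size at least $\exp[c_\eps (\log|A|)^{1/2} (\log K)^{-1-\eps}]$. Henriot obtained results of this type for $K \leq (\log |A|)^{1-o(1)}$. The first statement is new even for dense sets of integers, where it raises Raghavan's exponent in Roth's theorem from $1/6-o(1)$ to $1/4-o(1)$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We study the arithmetic progressions which the condition $|A+A| \leq K|A|$ forces in a finite subset $A$ of an abelian group, and in its sumset. For dense sets of integers these questions go back to Roth~\cite{roth} and Bourgain~\cite{bourgainlong}. Our purpose is to allow $K$ to be as large as possible in terms of $|A|$, with no assumption on the group.

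We begin with three-term progressions, that is, triples $(x,y,z)$ with $x+z = 2y$. A progression is called trivial if its terms are all equal, and proper if they are distinct. Following earlier work of Ruzsa~\cite{ruzsamodel} and Sanders~\cite{sanders3aps}, Henriot~\cite{henriot} proved the following statement, which matched the bounds then known in Roth's theorem.

\begin{theorem}[Henriot]
\label{thm:henriot}
There is an absolute constant $c>0$ such that every large enough finite subset $A$ of an abelian group with $|A+A| \leq c(\log|A|)(\log\log|A|)^{-7}|A|$ contains a nontrivial three-term arithmetic progression.
\end{theorem}

The dense problem has since changed considerably. Let $r_3(N)$ be the largest size of a subset of $\{1,\dots,N\}$ with no nontrivial three-term progression. Kelley and Meka~\cite{KM} showed that $r_3(N) \leq N\exp[-c(\log N)^{1/12}]$, and Bloom and Sisask~\cite{BSimprove} replaced $1/12$ by $1/9$. The best bound we are aware of is that of Raghavan~\cite{raghavan3}.

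\begin{theorem}[Raghavan]
\label{thm:raghavan}
For large $N$ we have
\[
r_3(N) \leq N\exp\big[-c(\log N/\log\log N)^{1/6}\big].
\]
\end{theorem}

For sets of integers, Ruzsa's modelling lemma~\cite{ruzsamodel} turns this into the range $\log K \leq (\log|A|)^{1/6-o(1)}$ in Theorem~\ref{thm:henriot}; see Schildkraut~\cite{schildkraut} for transfers of this kind in more general groups. Our main result gives a larger range, in every abelian group.

\begin{theorem}
\label{thm:3aps}
For every $\eps \in (0,\frac14)$ there is $c>0$ with the following property. Let $K \geq 2$, and let $A$ be a finite nonempty subset of an abelian group such that
\begin{equation}
\label{eq:range}
|A+A| \leq K|A| \quad\text{and}\quad K \leq \exp\big[ c(\log|A|)^{1/4-\eps} \big].
\end{equation}
Then $A$ contains a nontrivial three-term arithmetic progression.
\end{theorem}

\begin{corollary}
\label{cor:roth}
For every $\eps \in (0,\frac14)$ there is $c>0$ such that, for large $N$,
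\[
r_3(N) \leq N \exp\big[-c(\log N)^{1/4-\eps}\big].
\]
\end{corollary}

As in~\cite{henriot,sanders3aps}, the progression is proper whenever $A-A$ has no element of order~$2$. Behrend's construction~\cite{behrend} shows that the exponent $1/4$ cannot be replaced by one larger than $1/2$. We do not reach $1/2$, and we explain in Section~\ref{sec:remarks} where the loss occurs. In $\F_q^n$ with $q$ odd and fixed, the polynomial method~\cite{EG} gives much more than Theorem~\ref{thm:3aps}.

We turn to long progressions in sumsets. Green~\cite{green} showed that if $A \subset \{1,\dots,N\}$ has fixed positive density, then $A+A$ contains a progression of length $\exp[c(\log N)^{1/2}]$, while by Ruzsa~\cite{ruzsaniveau} no exponent larger than $2/3$ is possible. Croot, {\L}aba and Sisask~\cite{CLS} treated sets of integers of small doubling, and Henriot~\cite{henriot} extended their result as follows.

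\begin{theorem}[Henriot]
There is an absolute constant $c>0$ such that, if $A$ is a large enough finite subset of an abelian group with $|A+A| \leq K|A|$ and $2 \leq K \leq c(\log|A|)(\log\log|A|)^{-5}$, then $A+A$ contains a proper arithmetic progression or a coset of size at least
\[
\exp\Big[ c \Big( \frac{\log|A|}{K(\log K)^3} \Big)^{1/2} \Big].
\]
\end{theorem}

We keep the exponent $1/2$ of $\log|A|$ and remove the power of $K$.

\begin{theorem}
\label{thm:long}
For every $\eps \in (0,\frac14)$ there is $c>0$ with the following property. Let $K \geq 2$, and let $A$ be a finite nonempty subset of an abelian group satisfying~\eqref{eq:range}. Then $A+A$ contains a proper arithmetic progression or a coset of a subgroup, of size at least
\[
\exp\Big[ \frac{c(\log|A|)^{1/2}}{(\log K)^{1+\eps}} \Big].
\]
\end{theorem}

Lastly, let $A \,\wh{+}\, A$ be the set of sums of two distinct elements of $A$. The next estimate was obtained in~\cite{henriot} with $(\log|A|)^{-1+o(1)}$ in place of the exponential.

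\begin{corollary}
\label{cor:restricted}
For every $\eps \in (0,\frac14)$ there is $c>0$ such that every large enough finite subset $A$ of an abelian group satisfies
\[
|A \,\wh{+}\, A| \geq \big( 1 - \exp\big[-c(\log|A|)^{1/4-\eps}\big] \big) |A+A|.
\]
\end{corollary}

Apart from textbook facts, the only result we use without proof is Raghavan's bound in the Freiman--Ruzsa theorem~\cite{raghavanF}, quoted as Proposition~\ref{prop:freiman}. It is not needed for Corollary~\ref{cor:roth}.

It is enough to treat finite groups. Indeed, $A$ generates a group $\Z^n \times T$ with $T$ finite, and reducing $\Z^n$ modulo a large integer gives a Freiman isomorphism on $A$ and on $A+A$. Such maps preserve arithmetic progressions and cosets, in both directions.

\section{Overview}

We describe the argument for a set $A$ of density $e^{-L}$ in $\F_3^n$, ignoring factors $L^{o(1)}$. Let $f = e^L 1_A$, and suppose that $A+A$ misses a proportion $e^{-p}$ of the group. For a progression-free set we may take $p \approx L$. The method of Kelley and Meka~\cite{KM} produces probability measures of density $e^{-r}$, with $r \approx pL$, and for one of them, say $\beta$, the mean square of $f \ast \beta$ is at least $1+c$. In~\cite{BSimprove,KM,raghavan3}, almost-periodicity is applied to a pair of such measures, and a density increment by a constant factor costs a codimension of at least $r^2$. We obtain instead an increment by a factor $e^h$, for some $h \gg 1$, in codimension $\approx rh$. This has two ingredients.

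The first is an almost-periodicity result, proved in Section~\ref{sec:almost} with the tools of Sections~\ref{sec:bsyst} and~\ref{sec:spec}. For two measures of densities $e^{-k}$ and $e^{-R}$ it costs a codimension $O(Rk\log 2k)$, where the methods of Sanders~\cite{sandersBR} and Fei~\cite{fei} give $O(Rk^3)$ and $O(Rk^2)$. We first replace the two measures by the maximizers of a functional with an entropy penalty. After this, the $m$-th sample in the argument of Croot and Sisask~\cite{CS} costs $O(Rk/m)$ rather than $R$.

The second, in Section~\ref{sec:increment}, is a descent on $\|f\|_\infty$. Sifting twice more, we find a subspace $V$ of codimension $\approx rL$ such that $f \ast \mu_V$ satisfies essentially the same hypothesis as $f$. If $\|f \ast \mu_V\|_\infty \geq \exp(L^{1-\eps})$, then the increment on $V$ pays for its codimension. Otherwise we start again from $f \ast \mu_V$, with $L^{1-\eps}$ in place of $L$. This stops after $O(1/\eps)$ rounds.

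The numbers $h$ sum to at most $L$, so the whole iteration uses a codimension $\approx pL^2$. In a general group this is the dimension of a Bourgain system, whose radius shrinks to about $e^{-L}$ (Section~\ref{sec:roth}). Taking $p \approx L$ leads to Theorem~\ref{thm:3aps} in Section~\ref{sec:3aps}. The linear dependence on $p$ leads to Theorem~\ref{thm:long} in Section~\ref{sec:long}.

\section{Notation}

\textit{Functions.}
From now on $G$ is a finite abelian group, equipped with counting measure. For real functions on $G$ we write $\langle f,g \rangle = \sum_x f(x)g(x)$, $f \ast g(x) = \sum_y f(y)g(x-y)$ and $\wt f(x) = f(-x)$, and the norms $\|f\|_q$ are not normalized. For $u \in \Z$ and $X \subset G$ we put $u \cdot X = \{ux : x \in X\}$. The group of characters of $G$ is $\dual$.

\textit{Measures.}
A measure is a nonnegative function of sum $1$, and $\mu_X = 1_X/|X|$. For $f \geq 0$ and a nonempty set $W$ we put
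\[
\alpha(f;W) = \min \{ \|f \ast \nu\|_\infty : \nu \text{ is a measure supported on } W \}.
\]
This is increasing in $f$, and $|A|/|A+W| \leq \alpha(1_A;W) \leq 1$ for nonempty $A$.

\textit{Entropy.}
We write $\bH$, $\bI$ and $\bD$ for entropy, mutual information and Kullback--Leibler divergence, with natural logarithms, and $p_X$ for the law of $X$. We use the chain rule, Pinsker's inequality, and the bound $\sum_i \bI(V;X_i) \leq \bI(V;X_1,\dots,X_m)$ for independent $X_i$. If $\omega$ is a measure and $P$ is a positive function, Jensen's inequality gives
\begin{equation}
\label{eq:gibbs}
\E \log P(X) \leq \bD(X\|\omega) + \log \langle P,\omega \rangle .
\end{equation}
The negative part of $\log(p_X/\omega)(X)$ has mean at most $1$, so for $\Lambda>0$
\begin{equation}
\label{eq:tail}
\Prob\big( p_X(X) > e^{\Lambda}\omega(X) \big) \leq (\bD(X\|\omega)+1)/\Lambda .
\end{equation}

\textit{Constants.}
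The letters $c$ and $C$ denote positive constants which may change from line to line. They, and the constants implied by $\ll$ and $O(\cdot)$, may depend on $\eps$, and on other parameters only when we say so.

\section{Bourgain systems}
\label{sec:bsyst}

We use a slightly restricted form of the Bourgain systems of Green and Sanders~\cite{GS}, chosen so that the dimension grows additively under repeated intersection with Bohr sets.

\begin{definition}[Bourgain system]
A gauge on $G$ is a symmetric, subadditive function $\|\cdot\| : G \to [0,\infty]$ with $\|0\|=0$. The family $\mB = (B_\rho)_{\rho>0}$ of its balls $B_\rho = \{x : \|x\| \leq \rho\}$ is a Bourgain system of dimension $d \geq 1$ if each $B_\rho$ is a union of at most $2^d$ sets of diameter at most $\rho/2$.
\end{definition}

Thus the dimension is only an upper bound. The zero gauge gives the trivial system $B_\rho = G$, of dimension $1$.

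\begin{lemma}[Basic operations]
\label{lem:basic}
Let $\mB$ be a Bourgain system of dimension $d$.
\begin{enumerate}
\item We have $|\Sigma + B_{2\rho}| \leq 2^d|\Sigma+B_\rho|$ for all $\Sigma \subset G$, and $|B_{\lambda\rho}| \geq (\lambda/2)^d|B_\rho|$ for all $\lambda \in (0,1]$.
\item For $\lambda>0$ and $u \in \Z$, the families $(B_{\lambda\rho})_{\rho>0}$ and $u\cdot\mB = (u \cdot B_\rho)_{\rho>0}$ are Bourgain systems of dimension $d$.
\item For $\Gamma \subset \dual$, the sets
\[
B^\Gamma_\rho = \{x \in B_\rho : |1-\gamma(x)| \leq \rho \text{ for all } \gamma \in \Gamma\}
\]
form a Bourgain system of dimension $d+3|\Gamma|$, and $|B_\rho^\Gamma| \geq (\rho/4)^{d+3|\Gamma|}|B_1|$ for $\rho \leq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ball $B_{2\rho}$ is covered by $2^d$ translates of $B_\rho$, which gives (1). For (2), use the gauges $\|x\|/\lambda$ and $\min\{\|y\| : uy = x\}$, with $\min\emptyset=\infty$. For (3), use the maximum of $\|x\|$ and of the $|1-\gamma(x)|$. The arc $|1-z| \leq \rho$ of the unit circle has length at most $\pi\rho$, so it splits into $8$ arcs of diameter at most $\rho/2$. Taking a common refinement of the decompositions gives the dimension. The size bound follows from (1), since $B_2^\Gamma = B_2$.
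\end{proof}

The next lemma replaces Bourgain's notion of regularity~\cite{bourgainroth}.

\begin{lemma}[Regularity]
\label{lem:reg}
Let $\mB,\mB'$ be Bourgain systems of dimension $d$, let $\eta \in (0,1]$ and $\rho>0$, and put $\kappa = \eta\rho/16d$. There is $\sigma \in [\rho/2,\rho]$ such that $|B_{\sigma+\kappa}| \leq (1+\eta)|B_{\sigma-\kappa}|$ and $|B'_{\sigma+\kappa}| \leq (1+\eta)|B'_{\sigma-\kappa}|$.
\end{lemma}

\begin{proof}
The product $|B_t||B'_t|$ grows by a factor at most $4^d$ on $[\rho/2,\rho]$, which contains at least $2d/\eta$ consecutive intervals of length $2\kappa$. On one of them it grows by a factor at most $2^\eta \leq 1+\eta$.
\end{proof}

In the rest of this section and in Sections~\ref{sec:spec}--\ref{sec:increment}, we fix a Bourgain system $\mB$ of dimension $d$.

\begin{definition}[Dense measure]
A measure $\beta$ is $(r,\delta)$-dense if
\[
\|\beta\|_\infty \, |\Supp(\beta) + B_\delta| \leq e^r .
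\]
\end{definition}

For a nonempty set $\Sigma$ and $\delta>0$, let $\omega_{\Sigma,\delta}$ be the measure proportional to $\exp(-4d \dist(x,\Sigma)/\delta)$, where the distance is that of the gauge.

\begin{lemma}[Smooth weights]
\label{lem:weights}
The measure $\omega = \omega_{\Sigma,\delta}$ has the following properties.
\begin{enumerate}
\item If $\|t\|<\infty$, then $\omega(x+t) \leq e^{4d\|t\|/\delta}\omega(x)$ for all $x$.
\item We have $\omega \leq 1/|\Sigma|$ on $G$, and $\omega \geq 1/(2|\Sigma+B_\delta|)$ on $\Sigma$.
\item If $\Sigma = \{0\}$ and $U$ has law $\omega$, then $\E\|U\| \leq 3\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the triangle inequality. The normalizing sum is at least $|\Sigma|$. By Lemma~\ref{lem:basic} and a dyadic decomposition, it is at most
\[
\Big(1+\sum_{i \geq 0} 2^{d(i+1)}e^{-4d2^i}\Big)|\Sigma+B_\delta| \leq 2|\Sigma+B_\delta|,
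\]
which gives (2). When $\Sigma=\{0\}$ this sum is also at least $e^{-4d}|B_\delta|$, so
\[
\E\|U\| \leq 2\delta + \sum_{i \geq 1} 2^{i+1}\delta \cdot 2^{d(i+1)} e^{4d(1-2^i)} \leq 3\delta . \qedhere
\]
\end{proof}

\section{Spectral analysis on Bourgain systems}
\label{sec:spec}

We need a local form of Chang's lemma~\cite{chang} in terms of mutual information. The proof combines Riesz products, as in Sanders' local version~\cite{sandersother}, with the entropic point of view of~\cite{IMR}.

\begin{proposition}[Local spectrum annihilation]
\label{prop:chang}
Let $\eta,\kappa \in (0,1]$ and $I \geq 1$. Let $U$ have law $\omega = \omega_{\{0\},\eta}$, let $W$ be a discrete random variable with $\bI(U;W) \leq I$, and put
\[
\Delta = \big\{ \gamma \in \dual : \E \, |\E[\gamma(U) \mid W]|^2 \geq \tfrac12 \big\},
\qquad \rho = \frac{\kappa\eta}{2000\, d I}.
\]
There is $\Gamma \subset \dual$ with $|\Gamma| \leq 10I$ such that $|1-\gamma(t)| \leq \kappa$ for all $\gamma \in \Delta$ and $t \in B_\rho^\Gamma$.
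\end{proposition}

\begin{proof}
Suppose not, and let $n = \lfloor 10I \rfloor+1$. We may then choose successively $\gamma_1,\dots,\gamma_n \in \Delta$ and $t_j \in B_\rho^{\{\gamma_1,\dots,\gamma_{j-1}\}}$ with $|1-\gamma_j(t_j)|>\kappa$. Given complex numbers $c_i$ of modulus at most $1$, put
\[
P_j = \prod_{i \leq j} \big( 1+\tfrac12 \re (c_i\gamma_i) \big).
\]
Translation by $t_j$ preserves the support of $\omega$, and on this support it changes $\log (P_{j-1}\omega)$ by at most $n\rho + 4d\rho/\eta \leq \kappa/100$. Therefore
\[
|1-\gamma_j(t_j)| \, \Big| \sum_x P_{j-1}(x)\omega(x)\gamma_j(x) \Big| \leq \frac{\kappa}{50} \langle P_{j-1},\omega \rangle .
\]
It follows that $\langle P_j,\omega \rangle \leq 1.01 \langle P_{j-1},\omega \rangle$, and so $\langle P_n,\omega \rangle \leq e^{n/100}$ for every choice of the $c_i$.

For each value $w$ of $W$, apply~\eqref{eq:gibbs} to the law of $U$ given $W=w$, with $c_i(w) = \overline{\E[\gamma_i(U) \mid W=w]}$. Averaging over $w$ gives
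\[
\sum_{i \leq n} \E \log\big( 1+\tfrac12\re (c_i(W)\gamma_i(U)) \big) \leq I + n/100 .
\]
By concavity $\log(1+x/2) \geq \frac12\log\frac34 + \frac{x}{2}\log 3$ on $[-1,1]$, and $\re(c_i(W)\gamma_i(U))$ has mean at least $\frac12$. Each term on the left is thus at least $0.13$, contradicting $n>10I$.
\end{proof}

\section{Almost-periodicity on Bourgain systems}
\label{sec:almost}

This section contains our first main ingredient. The general scheme, in which one samples, takes a convolution power and applies Chang's lemma, is that of Croot and Sisask~\cite{CS} and Sanders~\cite{sandersBR}. The variables $Z_m$ below are a localized form of the distribution of almost-periods used by Fei~\cite{fei}. Extremizing an entropic functional is the strategy of~\cite{GGMT,raghavanF}, and Hosseini, Kelley and Lovett~\cite{HKL} also replace a factor of a convolution by the solution of a variational problem. What we add is the use of extremality in both factors to prove~\eqref{eq:information}.

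\begin{proposition}[Almost-periodicity]
\label{prop:almost}
Let $\theta \in (0,\frac1{10}]$, $\delta \in (0,1]$ and $k,R \geq 1$. Suppose that $\xi$ is a $(k,\delta)$-dense measure, $\zeta$ is an $(R,\delta)$-dense measure, and $S \subset G$ satisfies
\[
\xi \ast \zeta(S) \geq 1-\theta \quad\text{and}\quad |S|\,\|\xi\|_\infty \leq e^k .
\]
Then there are $\Gamma \subset \dual$, $\rho \in (0,\delta]$ and a measure $\tau$ with
\[
|\Gamma| \leq CRk\log 2k, \qquad \rho \geq \frac{\delta e^{-Ck}}{d^2R}, \qquad \|\tau\|_\infty \leq e^{Ck}\|\xi\|_\infty,
\]
such that $\tau(S+t) \geq 1-6\theta$ for all $t \in B_\rho^\Gamma$. Here $C$ depends only on $\theta$.
\end{proposition}

\begin{proof}
Constants in this proof depend on $\theta$. Put $a = \theta/2R$, $b = \theta/2k$ and
\[
\Lambda = \frac{7k}{\theta}, \quad \kappa = \theta e^{-\Lambda}, \quad n = \Big\lceil \log_2 \frac2\kappa \Big\rceil, \quad M = \Big\lceil \frac{4kn^2}{\theta^2} \Big\rceil, \quad \eta = \frac{\delta}{24dM}.
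\]
Note that $n \leq M \ll k^3$.

\textit{The extremal pair.}
Let $\omega_1 = \omega_{\Supp(\zeta),\delta}$ and $\omega_2 = \omega_{\Supp(\xi),\delta}$, and write $\bD_i(V) = \bD(V\|\omega_i)$. By compactness there are independent random variables $X,Y$ in $G$ which maximize
\[
\Prob(X+Y \in S) - a\bD_1(X) - b\bD_2(Y).
\]
Lemma~\ref{lem:weights}(2) gives $\bD_1(\zeta) \leq 2R$ and $\bD_2(\xi) \leq 2k$, so the maximum is at least $1-3\theta$. Hence
\begin{equation}
\label{eq:maximizer}
\Prob(X+Y \in S) \geq 1-3\theta, \qquad \bD_1(X) \leq 6R, \qquad \bD_2(Y) \leq 6k .
\end{equation}
Write $E(Z) = 4d\,\E\|Z\|/\delta$. Since $\bD_i(V) = -\bH(V) - \E\log\omega_i(V)$, Lemma~\ref{lem:weights}(1) shows that for independent $V$ and $Z$,
\begin{equation}
\label{eq:divergence}
0 \leq \bD_i(V+Z) \leq \bD_i(V) - \big(\bH(V+Z)-\bH(V)\big) + E(Z).
\end{equation}
For $Z$ independent of $(X,Y)$, let
\[
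\psi(Z) = \Prob(X+Y \in S) - \Prob(X+Y+Z \in S).
\]
Comparing $(X,Y)$ with $(X+Z,Y)$ and with $(X,Y+Z)$, we get from~\eqref{eq:divergence}
\begin{align}
\label{eq:extX}
\bH(X+Z)-\bH(X) &\leq \psi(Z)/a + E(Z), \\
\label{eq:extY}
\bH(Y+Z)-\bH(Y) &\leq \psi(Z)/b + E(Z).
\end{align}

\textit{Sampling.}
The following variables are constructed independently of $(X,Y)$. Let $U$ have law $\omega_{\{0\},\eta}$, let $X_1,\dots,X_M$ be copies of $X$, independent of each other and of $U$, and put $W_i = U+X_i$. For $1 \leq m \leq M$ write $W_{\leq m} = (W_1,\dots,W_m)$. Let $U_m$ be a fresh sample from the law of $U$ given $W_{\leq m}$, and put $Z_m = U-U_m$. By Lemma~\ref{lem:weights}(3), both $E(U)$ and $E(Z_m)$ are at most $1/M$.

We claim that if $Y'$ is independent of $X$ and of all these variables, then
\begin{equation}
\label{eq:sampling}
\big| \Prob(X+Y' \in S) - \Prob(X+Y'+Z_m \in S) \big|^2 \leq \frac{\bH(Y'+Z_m)-\bH(Y')}{2m}.
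\end{equation}
Indeed, $(U_m,W_{\leq m})$ has the same law as $(U,W_{\leq m})$, so $X_i+Z_m = W_i-U_m$ has the law of $X$ for each $i \leq m$. With $V = Y'+Z_m$, the left side of~\eqref{eq:sampling} is therefore $|\Prob(V+X_i \in S)-\Prob(V+X \in S)|^2$. By Pinsker's inequality this is at most $\frac12\bI(V;X_i)$. The claim follows on summing over $i$, because
\[
\sum_{i \leq m} \bI(V;X_i) \leq \bH(V) - \bH(V \mid X_1,\dots,X_m,Z_m) = \bH(V)-\bH(Y').
\]

\textit{The cost of sampling.}
By~\eqref{eq:sampling} and~\eqref{eq:extY} we have $2m\psi(Z_m)^2 \leq \psi(Z_m)/b+1/M$. As $b \leq 1$ and $m \leq M$, this forces $\psi(Z_m) \leq 1/(bm)$. For $1 \leq m<M$, the variable $U_m$ is independent of $W_{m+1}$ given $W_{\leq m}$. Hence, by~\eqref{eq:extX},
\begin{align*}
\bI(U;W_{m+1} \mid W_{\leq m}) &= \bH(U+X_{m+1} \mid W_{\leq m},U_m) - \bH(X) \\
&\leq \bH(X+Z_m)-\bH(X) \leq \frac1{abm}+\frac1M .
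\end{align*}
Also $\bI(U;W_1) = \bH(X+U)-\bH(X) \leq 6R+1$, by~\eqref{eq:maximizer} and~\eqref{eq:divergence}. The chain rule gives
\begin{equation}
\label{eq:information}
\bI(U;W_{\leq M}) \leq 6R+2+\frac{1+\log M}{ab} \ll Rk\log 2k .
\end{equation}

\textit{Passing to a Bohr set.}
Let $Z^{(j)}$ be a sum of $j$ independent copies of $Z_M$. For $0 \leq j<n$, the bounds~\eqref{eq:maximizer} and~\eqref{eq:divergence} give
\[
\bH(Y+Z^{(j+1)})-\bH(Y+Z^{(j)}) \leq \bH(Y+Z^{(j+1)})-\bH(Y) \leq 7k .
\]
Applying~\eqref{eq:sampling} with $m=M$ and $Y' = Y+Z^{(j)}$ for each such $j$, we obtain
\[
\Prob(X+Y+Z^{(n)} \in S) \geq 1-3\theta-n\sqrt{7k/2M} \geq 1-4\theta .
\]
By~\eqref{eq:tail}, the event $p_Y(Y) \leq e^\Lambda\omega_2(Y)$ has probability at least $1-\theta$. Let $Y^*$ be $Y$ conditioned on this event, and let $\tau$ be the law of $X+Y^*+Z^{(n)}$. Then $\tau(S) \geq 1-5\theta$. Since $\omega_2 \leq 1/|\Supp(\xi)| \leq \|\xi\|_\infty$, we also have
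\[
\|\tau\|_\infty \leq \|p_{Y^*}\|_\infty \leq 2e^\Lambda\|\xi\|_\infty,
\qquad \|1_S\|_2\|p_{Y^*}\|_2 \leq (2e^{\Lambda+k})^{1/2} \leq e^\Lambda .
\]
The Fourier transform of the law of $Z_M$ is $\phi(\gamma) = \E\,|\E[\gamma(U) \mid W_{\leq M}]|^2$. By Parseval's formula and Cauchy--Schwarz,
\[
|\tau(S+t)-\tau(S)| \leq e^\Lambda \max_{\gamma} \phi(\gamma)^n|1-\gamma(t)| .
\]
Take $\Gamma$ and $\rho$ from Proposition~\ref{prop:chang}, applied with $W = W_{\leq M}$. They satisfy the stated bounds by~\eqref{eq:information}. For $t \in B^\Gamma_\rho$, each character has either $|1-\gamma(t)| \leq \kappa$ or $\phi(\gamma)^n \leq \kappa/2$. Thus $|\tau(S+t)-\tau(S)| \leq e^\Lambda\kappa = \theta$.
\end{proof}

\section{Density increments on Bourgain systems}
\label{sec:increment}

We now come to the second ingredient. We start with the sifting lemma of Kelley and Meka~\cite{KM}, in a version for two different functions. The proof is the weighted argument of~\cite{raghavan3}, which is credited there to Bloom and Sisask.

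\begin{lemma}[Sifting]
\label{lem:sift}
Let $g_1,g_2$ be nonnegative functions, $g = g_1 \ast g_2$, and let $\pi$ be an $(r,\delta)$-dense measure. Let $\theta \in (0,1)$, $\ell>0$ and $m \in \mathbb{N}$ satisfy
\[
\langle g^m,\pi \rangle \geq e^{m\ell} \quad\text{and}\quad m\ell \geq 2r+2\log(4/\theta).
\]
Suppose also that
\[
\|g_1\|_\infty\|g_2\|_1 \leq e^{k_1}, \qquad
\|g_2\|_\infty \min\big( \|g_1\|_1, \|g_1\|_\infty|\Supp(g_2)+B_\delta| \big) \leq e^{k_2},
\]
and put $\delta' = \delta/64d$. Then there are measures $\xi$ and $\zeta$ such that
\begin{enumerate}
\item $\xi \ast \zeta(\{g \geq e^{\ell/2}\}) \geq 1-\theta$;
\item $\xi$ is $(r+mk_1,\delta')$-dense, $\Supp(\xi) \subset \Supp(\pi)+B_{\delta/4}$ and $\|\xi\|_\infty \leq e^{mk_1}\|\pi\|_\infty$;
\item $\zeta$ is $(1+mk_2,\delta')$-dense and $\Supp(\zeta) \subset B_{\delta/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_1 = \Supp(\pi)+B_{\delta/4}$. By Lemma~\ref{lem:reg} there is a ball $\Omega_2 \subset B_{\delta/4}$ with $|\Omega_2+B_{\delta'}| \leq 2|\Omega_2|$. On $\Supp(\pi)$ we have $\mu_{\Omega_1} \ast \mu_{\Omega_2} = 1/|\Omega_1| \geq e^{-r}\pi$, and so
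\[
\Pi := \langle g^m, \mu_{\Omega_1} \ast \mu_{\Omega_2} \rangle \geq e^{m\ell-r} \geq (4/\theta)e^{m\ell/2} \geq 4 .
\]
For $z \in G^m$ put $U_z(x) = \prod_i g_1(x+z_i)$ and $V_z(y) = \prod_i g_2(y-z_i)$, so that $\sum_z U_z(x)V_z(y) = g(x+y)^m$. Let $a_z = \langle U_z,\mu_{\Omega_1} \rangle$ and $b_z = \langle V_z,\mu_{\Omega_2} \rangle$. Choose $z$ with probability $a_zb_z/\Pi$, and put $\xi = U_z\mu_{\Omega_1}/a_z$ and $\zeta = V_z\mu_{\Omega_2}/b_z$. Then
\begin{align*}
\E \, \xi \ast \zeta(\{g<e^{\ell/2}\}) &\leq e^{m\ell/2}/\Pi \leq \theta/4, \\
\E \, a_z^{-1} &\leq \tfrac14 \textstyle\sum_z b_z = \tfrac14\|g_2\|_1^m, \\
\E \, b_z^{-1} &\leq \tfrac14 \textstyle\sum_{z : b_z>0} a_z \leq \tfrac14 \big(e^{k_2}/\|g_2\|_\infty\big)^m .
\end{align*}
The last line uses that $b_z>0$ forces each $z_i$ to lie in $\Omega_2-\Supp(g_2)$. By Markov's inequality there is $z$ for which (1) holds, $\xi \leq e^{mk_1}\mu_{\Omega_1}$ and $\zeta \leq e^{mk_2}\mu_{\Omega_2}$. This gives (3), and it gives (2) because $1/|\Omega_1| \leq \|\pi\|_\infty$.
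\end{proof}

The next definition records the hypothesis that we carry through the descent. It refers to a number $N>0$, fixed in this section, which plays the role of the size of the ambient group.

\begin{definition}
\label{def:pair}
Let $s \geq 2$, $\ell \geq 1/s$ and $\delta \in (0,1]$. A function $f \geq 0$ and a measure $\beta$ form an $(r,\ell,s,\delta)$-pair if $\beta$ is $(r,\delta)$-dense and
\[
\|f\|_1 \leq N, \qquad |\Supp(f \ast \beta)+B_\delta| \leq N, \qquad |\{f \ast \beta \geq e^\ell\}| \geq e^{-s\ell}N .
\]
\end{definition}

We call $\ell$ the level of the pair. It satisfies $\ell \leq \log\|f\|_\infty$.

\begin{lemma}[Smoothing a pair]
\label{lem:smooth}
For each $s \geq 2$ there is $C_s \geq 2$ such that the following holds for all $Q \geq C_s$. Let $(f,\beta)$ be an $(r,\ell,s,\delta)$-pair with $f \leq e^L$, where $1 \leq L \leq r$, and put $\delta' = \delta/64d$. Then there is a measure $\beta'$ for which one of the following holds.
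\begin{enumerate}
\item (Higher level) $(f,\beta')$ is a $(C_sr,\ell',s,\delta')$-pair for some $\ell' \geq Q\ell$.
\item (Smoothing) There are $\Gamma \subset \dual$ and $\rho \in (0,\delta]$ with
\[
|\Gamma| \leq CrL\log 2L, \qquad \rho \geq \delta e^{-C\ell}(dr)^{-4},
\]
such that for every measure $\nu$ on $B_\rho^\Gamma$, $(f \ast \nu,\beta')$ is a $(C_sr,\ell',s',\delta')$-pair for some $\ell' \geq \ell/20$.
\end{enumerate}
Here $C$ and $s'$ depend only on $s$ and $Q$.
\end{lemma}

\begin{proof}
Let $\theta = 1/500s$ and $T = \{f \ast \beta \geq e^\ell\}$. We use throughout that $1/s \leq \ell \leq L \leq r$.

\textit{First sifting.}
The function $g = \mu_T \ast \wt f$ satisfies $\langle g,\beta \rangle = \langle f \ast \beta,\mu_T \rangle \geq e^\ell$, so $\langle g^m,\beta \rangle \geq e^{m\ell}$ for all $m \geq 1$. Apply Lemma~\ref{lem:sift} with $g_1 = \mu_T$, $g_2 = \wt f$, $\pi = \beta$, $k_1 = s\ell$, $k_2 = L$, and the least admissible $m$, which is $O_s(r/\ell)$. We obtain a $(C_sr,\delta')$-dense measure $\beta'$ supported on $\Supp(\beta)+B_{\delta/4}$, and an $(R,\delta')$-dense measure $\zeta$ with $R \ll_s rL/\ell$. Writing $F = f \ast \beta'$, we have
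\[
\langle F \ast \zeta,\mu_T \rangle = \langle g,\beta' \ast \zeta \rangle \geq (1-\theta)e^{\ell/2} \geq e^{\ell/3}.
\]
Moreover $|\Supp(F)+B_{2\delta'}| \leq N$. This gives the support condition of Definition~\ref{def:pair} in both conclusions, as we shall have $\rho \leq \delta'$.

\textit{Truncation.}
Suppose that (1) fails, so that $|\{F \geq e^t\}| < e^{-st}N$ for all $t \geq Q\ell$. Then $F' = \min(F,e^{Q\ell})$ satisfies
\[
\|F-F'\|_1 = \int_{Q\ell}^\infty e^t \, |\{F \geq e^t\}| \, dt \leq e^{-Q\ell}N .
\]
If $C_s$ is large enough, it follows that
\[
\langle (F-F') \ast \zeta,\mu_T \rangle \leq e^{(s-Q)\ell} \leq e^{1-Q/s} \leq \frac{1}{12s} \leq e^{\ell/3}-e^{\ell/4}.
\]
Hence $\langle F' \ast \zeta,\mu_T \rangle \geq e^{\ell/4}$. From here on, constants depend on $s$ and $Q$.

\textit{Second sifting.}
The measure $\mu_T$ is $(s\ell,\delta')$-dense, and $\|\mu_T\|_\infty \leq e^{s\ell}/N$. Apply Lemma~\ref{lem:sift} with $g_1 = F'$, $g_2 = \zeta$, $\pi = \mu_T$, $k_1 = Q\ell$ and $k_2 = Q\ell+R$, and with $(s\ell,\ell/4,\delta')$ in place of $(r,\ell,\delta)$. This time $m \ll 1$ is admissible. With $\delta'' = \delta'/64d$, we obtain a $(k,\delta'')$-dense measure $\xi$ and an $(R',\delta'')$-dense measure $\zeta'$ such that
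\[
1 \leq k \ll \ell, \qquad 1 \leq R' \ll rL/\ell, \qquad \|\xi\|_\infty \leq e^k/N, \qquad \xi \ast \zeta'(S) \geq 1-\theta,
\]
where $S = \{F' \ast \zeta \geq e^{\ell/8}\}$. Note that $|S| \leq \|F'\|_1 \leq N$.

\textit{Almost-periodicity.}
Apply Proposition~\ref{prop:almost} to $\xi$, $\zeta'$ and $S$. Since $R'k \ll rL$, $k \ll L$ and $R' \ll r^2$, the resulting $\Gamma$ and $\rho \leq \delta''$ satisfy the bounds in (2). Let $\tau$ be the resulting measure and $\tau' = \tau \ast \wt\zeta$, so that $\|\tau'\|_\infty \leq e^{C'\ell}/N$ with $C' \ll 1$. For any measure $\nu$ on $B_\rho^\Gamma$,
\[
\langle F \ast \nu,\tau' \rangle \geq \langle F' \ast \zeta \ast \nu,\tau \rangle \geq (1-6\theta)e^{\ell/8} \geq e^{\ell/10}.
\]
Let $s' = 20(C'+s)+1$. If we had $|\{F \ast \nu \geq e^t\}| < e^{-s't}N$ for all $t \geq \ell/20$, then
\[
e^{\ell/10} \leq e^{\ell/20} + e^{C'\ell}\int_{\ell/20}^\infty e^{(1-s')t}\,dt \leq e^{\ell/20}+\frac1{s'-1} < e^{\ell/20}+\frac{\ell}{20},
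\]
which is false. So $(f \ast \nu,\beta')$ is a pair of some level $\ell' \geq \ell/20 \geq 1/s'$, as required.
\end{proof}

We can now carry out the descent.

\begin{proposition}[Density increment]
\label{prop:increment}
Let $\eps \in (0,1)$, and let $(f,\beta)$ be an $(r,\ell,s,\delta)$-pair with $f \leq e^L$, where $1 \leq L \leq r$. Then there are $h \geq c$, $\Gamma \subset \dual$ and $\rho \in (0,\delta]$ such that
\[
\alpha(f;B_\rho^\Gamma) \geq e^h, \qquad |\Gamma| \leq CrL^\eps h, \qquad \log(\delta/\rho) \leq Ch\log^2(2dr).
\]
The constants depend only on $\eps$ and $s$.
\end{proposition}

\begin{proof}
Let $J = \lceil 3/\eps \rceil$ and $L_j = L^{1-j/J}$. We perform at most $J$ rounds, numbered from $0$. Round $j$ starts from an $(r_j,\ell_j,s_j,\delta_j)$-pair $(f_j,\beta_j)$, in which $f_j$ is the convolution of $f$ with a measure, $f_j \leq e^{L_j}$, the number $s_j$ depends only on $s$, $\eps$ and $j$, and
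\begin{equation}
\label{eq:invariant}
r \leq r_j \ll rL^{j/J^2}, \qquad \log(\delta/\delta_j) \ll \log(2L)\log(2d).
\end{equation}
Round $0$ starts from $(f,\beta)$.

In round $j$ we apply Lemma~\ref{lem:smooth} with $L_j$ in place of $L$ and $Q = (C_{s_j})^{J^2}$, and we repeat this for as long as case (1) occurs. If it occurs $n$ times, then $Q^n/s_j \leq L$, because no level exceeds $L$. Thus $n \ll \log 2L$ and $(C_{s_j})^n \ll L^{1/J^2}$. We therefore reach case (2), with output parameters $r_{j+1}$ and $\delta_{j+1}$ satisfying~\eqref{eq:invariant}, and with
\[
|\Gamma| \ll rL^{1/J}L_j\log 2L .
\]
Write $\alpha(f;B_\rho^\Gamma) = e^h$, let $\nu$ be a measure attaining this minimum, and put $f_{j+1} = f_j \ast \nu$. Then $f_{j+1} \leq e^h$, and $f_{j+1}$ belongs to an $(r_{j+1},\ell_{j+1},s_{j+1},\delta_{j+1})$-pair. In particular $h \geq \ell_{j+1} \geq 1/s_{j+1} \gg 1$. The pair to which Lemma~\ref{lem:smooth} was last applied had level at most $20\ell_{j+1} \leq 20h$, so $\rho$ satisfies the required bound.

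If $j+1<J$ and $h \leq L_{j+1}$, we proceed to round $j+1$. Otherwise we stop. In that case $h \gg L_{j+1}$, because $L_J=1$, and so
\[
|\Gamma| \ll rL^{2/J}(\log 2L)\,h \ll rL^\eps h . \qedhere
\]
\end{proof}

\section{Roth's theorem for Bourgain systems}
\label{sec:roth}

It remains to produce a pair from a set whose sumset is deficient. For this we follow the H\"older and unbalancing steps of Kelley and Meka~\cite{KM}, in the form given by Bloom and Sisask~\cite{BSexpo}, together with Bourgain's averaging over two scales~\cite{bourgainroth}. As in~\cite{raghavan3}, it matters that the radii do not depend on the density. The parameter $u$ below will be $2$ for three-term progressions and $1$ for long progressions.

\begin{proposition}[Iterative lemma]
\label{prop:iterative}
Let $\eps \in (0,1)$, $p,L \geq 1$ and $u \in \{1,2\}$. Let $\mB$ be a Bourgain system of dimension $d$, and write $\mD = (D_\rho)_{\rho>0}$ for $u \cdot \mB$. Suppose that $A \subset G$ satisfies $\alpha := \alpha(1_A;B_1) \geq e^{-L}$. Then one of the following holds.
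\begin{enumerate}
\item (Many sums) There are $x \in G$ and $\sigma \in [c/d,1]$ such that
\[
|B_{(1-c/d)\sigma}| \geq \tfrac12|B_\sigma|, \qquad |A \cap (x+B_\sigma)| \geq \tfrac12\alpha|B_\sigma|,
\]
and $1_A \ast 1_A(2x+y) \geq \frac14\alpha^2|B_\sigma|$ for all but at most $e^{-p}|D_\sigma|$ elements $y \in D_\sigma$.
\item (Density increment) There are $h \geq c$, $\Gamma \subset \dual$ and $\rho \in (0,1]$ such that
\[
\alpha(1_A;D_\rho^\Gamma) \geq e^h\alpha, \quad |\Gamma| \leq CpL^{1+\eps}h, \quad \log(1/\rho) \leq Ch\log^2(2dpL).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta>0$ be a small absolute constant and $f = 1_A/\alpha$. By Lemma~\ref{lem:reg} there is $\sigma_0 \in [\frac12,1]$ with $|B_{\sigma_0+\kappa_0}| \leq (1+\eta)|B_{\sigma_0-\kappa_0}|$, where $\kappa_0 = \eta/16d$. Applying that lemma to $\mB$ and $\mD$ with $\rho = \kappa_0/100$ gives similarly a radius $\sigma$ and a width $\kappa = \eta\kappa_0/1600d$. Put $B = B_{\sigma_0}$, and note that $D_t \subset B_{2t}$ for all $t$.

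\textit{Choice of a centre.}
If $\alpha(f;D_{\kappa/2}) \geq 1+\eta$, then (2) holds with $\Gamma$ empty. Otherwise $f \ast \nu \leq 1+\eta$ for some measure $\nu$ on $B_\kappa$, and hence for every $E \subset G$
\begin{equation}
\label{eq:upper}
\langle f,1_E \rangle \leq \langle f \ast \nu,1_{E+B_\kappa} \rangle \leq (1+\eta)|E+B_\kappa| .
\end{equation}
In particular $f \ast \mu_B$ and $f \ast \mu_{B_\sigma}$ are at most $1+3\eta$ everywhere. By the definition of $\alpha$, applied to the measure $\frac12(\mu_B+\mu_{B_\sigma})$, their average is at least $1$ at some point $x$. Both are then at least $1-3\eta$ at $x$. Translating $A$, we assume that $x=0$.

Let $f_0 = f1_B$ and $g = f_0-1_B$, so that $\|f_0\|_1 = (1+O(\eta))|B|$. For $y \in B_{\kappa_0/2}$, the set $B \setminus (y+B)$ lies in $E = B \setminus B_{\sigma_0-\kappa_0/2}$, and $|E+B_\kappa| \leq \eta|B|$. By~\eqref{eq:upper}, each of $f_0 \ast 1_B(y)$, $\wt f_0 \ast 1_B(y)$ and $1_B \ast 1_B(y)$ is therefore $(1+O(\eta))|B|$. Thus on $B_{\kappa_0/2}$ we have
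\begin{equation}
\label{eq:balanced}
g \ast g = f_0 \ast f_0 - |B| + O(\eta|B|), \qquad g \ast \wt g = f_0 \ast \wt f_0 - |B| + O(\eta|B|).
\end{equation}

Assume that (1) fails for this choice of $x$ and $\sigma$. Only its last clause can fail, so $f_0 \ast f_0 \leq |B|/4$ on a proportion at least $e^{-p}$ of $D_\sigma$. At these points $|g \ast g| \geq |B|/2$.

\textit{Unbalancing.}
By Lemma~\ref{lem:reg} there is a ball of $\mD$ inside $D_{\kappa/2}$ whose uniform measure $\omega$ is $(1,\delta)$-dense with respect to $\mD$, where $\delta = \kappa/32d$. Let $Y_1,Y_2$ be independent with law $\omega$, and let $q = 2\lceil p \rceil$. Since $\mu_{D_\sigma} \leq 2\mu_{D_{\sigma+\kappa}} \ast \omega \ast \omega$, there is $w \in G$ with
\[
\E \, (g \ast g(w+Y_1+Y_2))^q \geq \tfrac12e^{-p}(|B|/2)^q \geq (|B|/8)^q .
\]
For $z \in G^j$ put $a_j(z) = \E\prod_{i \leq j} g(Y_1+z_i)$. The left side above equals $\sum_z a_q(z)a_q(w-z_1,\dots,w-z_q)$, which is at most $\sum_z a_q(z)^2$. On the other hand, $\Theta = g \ast \wt g(Y_1-Y_2)/|B|$ satisfies $\E\,\Theta^j = |B|^{-j}\sum_z a_j(z)^2$. All moments of $\Theta$ are thus nonnegative, and $\E\,\Theta^q \geq 8^{-q}$. It follows that
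\[
\E(1+\Theta)^{16q} \geq \binom{16q}{q}8^{-q} \geq 2^q .
\]
Let $\Phi = f_0 \ast \wt f_0/|B|$. By~\eqref{eq:balanced}, the $L^{16q}$ norm of $\Phi(Y_1-Y_2)$ is at least $2^{1/16}-O(\eta) \geq e^{1/25}$. Fixing $Y_2$ and using H\"older's inequality, we find a translate $\pi$ of $\omega$, supported on $D_\kappa$, with $\langle \Phi^m,\pi \rangle \geq e^{m/25}$ for $m = 200q$.

\textit{Construction of a pair.}
Apply Lemma~\ref{lem:sift} in the system $\mD$, with $g_1 = f_0$, $g_2 = \wt f_0/|B|$, $\ell = 1/25$, $\theta = 1/200$ and $k_1=k_2=L+1$. Put $r = 1+m(L+1) \ll pL$ and $\delta' = \delta/64d$. We get $(r,\delta')$-dense measures $\xi,\zeta$ supported on $D_{2\kappa}$ such that, by Parseval's formula and Cauchy--Schwarz,
\[
\|f_0 \ast \xi\|_2\|f_0 \ast \zeta\|_2 \geq |B| \langle \Phi,\xi \ast \zeta \rangle \geq (1-\theta)e^{1/50}|B| \geq 1.015|B| .
\]
So for some $\beta \in \{\xi,\zeta\}$, the function $F = f_0 \ast \beta$ satisfies
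\[
1.015|B| \leq \|F\|_2^2 \leq e^{1/200}\|F\|_1 + \int_{1/200}^\infty 2e^{2t}\,|\{F \geq e^t\}|\,dt .
\]
The first term on the right is at most $1.006|B|$. With $N = 2|B|$, there must then be $t \geq 1/200$ such that $|\{F \geq e^t\}| \geq e^{-1000t}N$, as otherwise the integral is at most $4|B|/998$. Also $\|f_0\|_1 \leq N$, and $\Supp(F)+D_{\delta'} \subset B_{\sigma_0+\kappa_0}$. Hence $(f_0,\beta)$ is an $(r,t,1000,\delta')$-pair for the system $\mD$. Since $f_0 \leq f \leq e^L$ and $\delta' \gg d^{-4}$, Proposition~\ref{prop:increment} gives (2).
\end{proof}

Iterating this gives the structural result behind both of our theorems.

\begin{proposition}
\label{prop:structure}
Let $\eps \in (0,1)$, $p,L \geq 1$ and $u \in \{1,2\}$, and let $\mB$ be a Bourgain system of dimension $d$. Suppose that $A \subset G$ is nonempty, that $|A+B_1| \leq e^L|A|$, and that multiplication by $u$ is injective on $A$. Then there are $x \in G$ and a Bourgain system $\mB'$ of dimension $d' = d+CpL^{2+\eps}$ such that, with $B' = B'_1$,
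\begin{gather*}
|B'| \geq \exp\big[-Cd'L\log^2(2d')\big]|B_1|, \qquad |B'_{1-c/d'}| \geq \tfrac12|B'|, \\
|A \cap (x+B')| \geq \tfrac12e^{-L}|B'|,
\end{gather*}
and $1_A \ast 1_A(2x+y) \geq \frac14e^{-2L}|B'|$ for all but at most $e^{-p}|B'|$ elements $y \in u \cdot B'$.
\end{proposition}

\begin{proof}
Start from $\mB^{(0)} = \mB$, for which $\alpha(1_A;B_1) \geq e^{-L}$, and apply Proposition~\ref{prop:iterative} repeatedly. If case (2) occurs for $\mB^{(i)}$, with parameters $h_i,\Gamma_i,\rho_i$ and $\mD = u \cdot \mB^{(i)}$, we set $\mB^{(i+1)} = (D^{\Gamma_i}_{\rho_it})_{t>0}$. Since $\alpha(1_A;\cdot) \leq 1$, we have $\sum_i h_i \leq L$. So case (1) occurs after $O(L)$ steps, and by Lemma~\ref{lem:basic} all the systems have dimension $d+3\sum_i|\Gamma_i| \leq d'$.

Some translate of $B_1^{(i)}$ contains at least $e^{-L}|B_1^{(i)}|$ elements of $A$. By injectivity, $|u \cdot B_1^{(i)}| \geq e^{-L}|B_1^{(i)}|$, and Lemma~\ref{lem:basic} gives
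\[
|B_1^{(i+1)}| \geq (\rho_i/4)^{d'}e^{-L}|B_1^{(i)}| \geq \exp\big[-Cd'h_i\log^2(2d')\big]|B_1^{(i)}| .
\]
We take for $\mB'$ the last system, dilated by the factor $\sigma$ of case (1). This dilation loses a further factor of at most $(2/\sigma)^{d'}$ in size.
\end{proof}

\begin{proposition}[Local Roth theorem]
\label{prop:localroth}
Let $\eps \in (0,1)$ and $L \geq 1$, and let $\mB$ be a Bourgain system of dimension $d$. Suppose that $A \subset G$ is nonempty, that $|A+B_1| \leq e^L|A|$, and that $A-A$ has no element of order $2$. Then the number of three-term arithmetic progressions in $A$ is at least
\[
\exp\big[-C(d+L^{3+\eps})L\log^2(2dL)\big]\,|B_1|^2 .
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:structure} with $u=2$ and $p = L+2$. The elements $y = 2(a-x)$ with $a \in A \cap (x+B')$ are distinct, and at least $\frac14e^{-L}|B'|$ of them are not exceptional. Hence $\sum_{a \in A} 1_A \ast 1_A(2a) \geq \frac1{16}e^{-3L}|B'|^2$.
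\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:roth}]
A progression-free set $A \subset \{1,\dots,N\}$ remains so in $G = \Z/(2N+1)\Z$. Apply Proposition~\ref{prop:localroth} with the trivial system and $L = \log(e|G|/|A|)$. This gives $|A| \geq \exp(-CL^{4+2\eps})|G|^2$, whence $L \gg (\log N)^{1/(4+2\eps)} \geq (\log N)^{1/4-\eps}$.
\end{proof}

\section{From small doubling to three-term arithmetic progressions}
\label{sec:3aps}

As in~\cite{henriot,sanders3aps}, we enter a Bourgain system through a theorem of Freiman type. A convex coset progression of dimension $n$ is a set $H+\phi(\Z^n \cap \mathcal{K})$, where $H$ is a subgroup of $G$, $\phi : \Z^n \to G$ is a homomorphism, and $\mathcal{K} \subset \R^n$ is a centrally symmetric convex body. The following is the main theorem of~\cite{raghavanF}.

\begin{proposition}[Raghavan]
\label{prop:freiman}
Suppose that $A \subset G$ satisfies $|A+A| \leq K|A|$, and let $k = C\log(3K)\log\log(3K)$ with $C$ a large absolute constant. Then $A$ is covered by at most $e^k$ translates of a convex coset progression of dimension at most $k$ and size at most $e^k|A|$.
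\end{proposition}

\begin{lemma}
\label{lem:model}
Let $K \geq 2$, and let $A \subset G$ be nonempty with $|A+A| \leq K|A|$. There are $1 \leq L \ll \log(3K)\log\log(3K)$, a nonempty set $A' \subset A$ and a Bourgain system $\mB$ of dimension $L$ such that
\[
|A'+B_1| \leq e^L|A'| \quad\text{and}\quad |B_1| \geq e^{-L}|A| .
\]
\end{lemma}

\begin{proof}
The progression given by Proposition~\ref{prop:freiman} is the ball $B_1$ for the gauge $\|x\| = \min\{\|v\|_{\mathcal{K}} : v \in \Z^n,\ \phi(v) \in x+H\}$. Since $\mathcal{K}$ is covered by $9^n$ translates of $\frac14\mathcal{K}$, this gauge defines a Bourgain system of dimension $4k$. Let $A'$ be a largest intersection of $A$ with a translate of $B_1$. Then $|B_1| \geq |A'| \geq e^{-k}|A| \geq e^{-2k}|B_1|$, and $|A'+B_1| \leq |B_2| \leq 2^{4k}|B_1|$. So we may take $L = 5k$.
\end{proof}

Applying Proposition~\ref{prop:localroth} to $A'$, with $\eps/2$ in place of $\eps$, we obtain a counting result.

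\begin{proposition}
\label{prop:count}
Let $\eps \in (0,1)$ and $K \geq 2$. Suppose that $A \subset G$ satisfies $|A+A| \leq K|A|$, and that $A-A$ has no element of order $2$. Then $A$ contains at least $\exp[-C(\log K)^{4+\eps}]\,|A|^2$ three-term arithmetic progressions.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:3aps}]
If $x-y$ has order $2$ for some $x,y \in A$, then $(x,y,x)$ is a nontrivial progression. Otherwise Proposition~\ref{prop:count} applies. Since $(4+\eps)(\frac14-\eps)<1$, the number of progressions exceeds $|A|$ when the constant in~\eqref{eq:range} is small enough, and so one of them is nontrivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:restricted}]
We use the known deduction, for which see~\cite{sanders3aps}. Each element of $(A+A) \setminus (A \,\wh{+}\, A)$ has the form $2a$ with $a \in A$. Choose one such $a$ for each element, and let $S$ be the set so obtained. If $x+z=2y$ in $S$, then $x=z$, so $2x=2y$ and $x=y$. Thus $S$ has only trivial progressions. If $|S| \leq |A|^{1/2}$ we are done. Otherwise Theorem~\ref{thm:3aps} gives $|A+A| \geq |S+S| \geq \exp[c(\log|A|)^{1/4-\eps}]\,|S|$.
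\end{proof}

\section{From small doubling to long arithmetic progressions}
\label{sec:long}

Proposition~\ref{prop:structure} shows that $A+A$ covers almost all of a translate of a large ball. We conclude by a packing argument, along the lines of~\cite{CLS,henriot}. The next lemma is a variant of one in~\cite[Section~8]{henriot}.

\begin{lemma}
\label{lem:apcoset}
Let $\mB$ be a Bourgain system, and let $n \geq 2$ be an integer with $|B_\lambda| \geq n$. Then $B_{n^2\lambda}$ contains a set $P$ with $n \leq |P| \leq n^2$ which is a proper arithmetic progression or a subgroup.
\end{lemma}

\begin{proof}
If some $t \in B_\lambda$ has order at least $n$, take $P = \{0,t,\dots,(n-1)t\}$. Otherwise start from the trivial subgroup and, as long as the current subgroup has fewer than $n$ elements, adjoin an element of $B_\lambda$ lying outside it. Each step multiplies the size by a factor between $2$ and $n$, so we end with a subgroup $P$ with $n \leq |P| \leq n^2$. It has at most $n$ generators, each of order less than $n$, so its elements are sums of at most $n^2$ elements of $B_\lambda$.
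\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Let $c_1>0$ be a small constant, and put
\[
p = c_1(\log|A|)^{1/2}(\log K)^{-1-\eps}, \qquad n = \lfloor e^{p/3} \rfloor .
\]
Since $(2+2\eps)(\frac14-\eps)<\frac12$, we have $p \geq \max(20,(\log K)^{1+\eps})$ once the constant in~\eqref{eq:range} is small in terms of $c_1$. The constants below do not depend on $c_1$.

Take $A'$, $\mB$ and $L$ from Lemma~\ref{lem:model}, and apply Proposition~\ref{prop:structure} to them with $u=1$ and with $\eps/2$ in place of $\eps$. We obtain a point $x$ and a system $\mB'$ of dimension $d' \ll p(\log K)^{2+\eps} \ll p^3$. As $L \ll (\log K)^{1+\eps/2}$, we have $L\log^2(2d') \ll p$. Let $\kappa = c/d'$ be such that $|B'_{1-\kappa}| \geq \frac12|B'|$, and put $\lambda = \kappa/n^2$. By Lemma~\ref{lem:basic},
\[
\log|B'_\lambda| \geq \log|A|-Cd'p \geq (1-Cc_1^2)\log|A| \geq \log n
\]
if $c_1$ is small enough. Lemma~\ref{lem:apcoset} provides a proper progression or a subgroup $P \subset B'_\kappa$ with $n \leq |P| \leq n^2 < \frac12e^p$.

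For each $t \in P$, at most $e^{-p}|B'|$ elements $y \in B'_{1-\kappa}$ satisfy $2x+y+t \notin A+A$. Since $|P|e^{-p}|B'| < |B'_{1-\kappa}|$, there is $y$ with $2x+y+P \subset A+A$.
\end{proof}

\section{Remarks}
\label{sec:remarks}

We first record a consequence of Proposition~\ref{prop:almost} for Bogolyubov's lemma. Let $A \subset G$ have density at least $e^{-L}$, where $L \geq 1$. Take the trivial system, $\xi = \zeta = \mu_A$, $S = A+A$ and $\theta = 1/20$. For $t \in B_\rho^\Gamma$ the sets $S$ and $S+t$ both have $\tau$-measure greater than $\frac12$, so they meet. Hence $2A-2A$ contains a Bohr set of rank $O(L^2\log 2L)$ and radius $e^{-O(L)}$. Sanders~\cite{sandersBR} obtained the rank $O(L^4)$, and Fei~\cite{fei} and Hosseini, Kelley and Lovett~\cite{HKL} obtained $O(L^3)$, in each case with a larger radius than ours. In $\F_2^n$, the codimension $O(L^2)$ was known for sums of eight~\cite{HKL} or twelve~\cite{PRS} copies of $A$.

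Secondly, we indicate what separates Theorem~\ref{thm:3aps} from the exponent $1/2$. Our loss of $L^{4+\eps}$ in the exponent is the product of a dimension $L^{3+\eps}$ and a factor $L$ coming from the radius. The term $dL$ cannot be removed from Proposition~\ref{prop:localroth}. Indeed, let $M \geq (3d)^4$, let $A$ be the most popular sphere centred at the origin in $[-M,M]^d \cap \Z^d$, and let $B_1$ be the box of half-side $M/d$, all embedded in a large finite quotient of $\Z^d$. Then we may take $L \asymp \log M$, while $A$ contains only $|A| \leq e^{-cdL}|B_1|^2$ progressions. An iteration of the present kind would thus have to stay in dimension $L^{1+o(1)}$ to match Behrend's construction, and we do not know how to achieve this.

\end{document}
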